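\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\bs}[1]{\boldsymbol{#1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}

\title{\bf Best Possible Efficiency Guarantees for\\ Exact $D$- and $A$-Optimal Designs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
In applications, an exact optimal design is usually sought by a computer search over a set of candidate runs. This paper determines the largest efficiency that any polynomial-time search can guarantee, assuming $\mathrm{P}\neq\mathrm{NP}$. For $p$ parameters and $n=\alpha p$ runs, with replication allowed, the threshold is $e^{-1}\{\alpha/(\alpha-1)\}^{\alpha-1}$ under the $D$-criterion and $1-1/\alpha$ under the $A$-criterion. Known rounding algorithms reach both thresholds, and we prove that exceeding either by any constant is NP-hard. For saturated designs the thresholds are $1/e$ and $0$. Hence the base $\sqrt e$ in Nikolov's approximation of the largest subdeterminant and the largest simplex is optimal, and the saturated $A$-optimal design problem has no constant-factor approximation. The results follow from a study of the exchange formula for a Bayesian $A$-criterion. It shows that a nearly orthogonal design can be hidden among candidates so well that no efficient search does appreciably better than runs drawn at random from a sphere.
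\end{abstract}

\section{Introduction}\label{s:intro}

An experimenter who can afford $n$ runs to estimate $p$ effects must choose those runs from the treatment combinations that are feasible. Mixture constraints, forbidden settings and fixed pools of experimental units often rule out the classical designs, so the choice is left to an algorithm \citep{atkinson2007}. The same problem arises in sensor placement and column subset selection. In geometry it is the problem of finding the largest simplex in a polytope.

The feasible runs are represented by a finite candidate set $\mathcal X\subset\mathbb Q^p$. A design is an $n\times p$ matrix $\bs X$ whose rows $\bs x_i^T$ come from $\mathcal X$, with replication allowed, and its information matrix is $\bs M=\bs X^T\bs X$. The $D$-criterion seeks to maximize $|\bs M|^{1/p}$ and the $A$-criterion seeks to minimize $\tr(\bs M^{-1})$. Exact optimization is NP-hard \citep{welch1982,nst2022}, so an algorithm is judged by the efficiency it can guarantee relative to the optimal design.

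\citet{nikolov2015} showed that $D$-efficiency $1/e$ can be guaranteed when $n=p$. Guarantees for larger run sizes and for the $A$-criterion followed \citep{singhxie2020,nst2022}. The negative results are much weaker. For $n=p$, \citet{disumma2015} and \citet{nst2022} proved, for the $D$- and $A$-criterion respectively, that some constant efficiency below one is NP-hard to guarantee. To our knowledge, it has remained open whether $1/e$ can be improved, and whether any positive constant $A$-efficiency can be guaranteed for saturated designs. This paper answers both questions in the negative and finds the exact thresholds for every rational ratio $n/p$.

A small example shows the source of the difficulty. Let $p=n=4$, and let $\mathcal X$ consist of the rows of $\bs I$ and the rows of $\bs H/2$, where $\bs H$ is a Hadamard matrix. Either set of four rows gives $\bs M=\bs I$. Every nonsingular design that draws on both sets has $|\bs M|=1/4$, and hence $D$-efficiency $0.707$. The criterion therefore rewards runs that agree on which orthogonal basis to use. With many bases in a large dimension, complete disagreement lowers the efficiency to about $1/e$. Our candidate sets make agreement as hard as satisfying a Boolean formula.

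The challenge is to bound the criterion for every design from such a set. One of our tools is an exchange formula. \citet{stallrich2022} used such formulas to prove facts about optimal screening designs. Their starting point is that the $D$-criterion responds to a change in one coordinate as a convex quadratic, whose coefficients come from the rest of the design. They also observe that the $A$-criterion's update is built from the same quadratic, and that the formulas persist under a prior. We examine the Bayesian form of this quadratic after removing a small group of runs. Averaging it over exchanges of sign ties it to the Bayesian $A$-criterion of the whole design.

This paper makes two contributions. The first is a gap theorem for the Bayesian $A$-criterion: it is NP-hard to distinguish candidate sets that contain a nearly orthogonal design from those in which no design is appreciably better than a random one. The second is the resulting pair of sharp thresholds for the $D$- and $A$-criteria. The reduction is deterministic and needs no assumption beyond $\mathrm P\ne\mathrm{NP}$.

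Section~\ref{s:back} reviews the known guarantees and hardness results. Section~\ref{s:theory} develops the exchange formulas and states the main results, and Section~\ref{s:ex} gives examples. Section~\ref{s:construct} constructs the candidate sets. Section~\ref{s:disc} discusses the scope of the results and some open problems. All proofs are in the Supplementary Materials in Section~\ref{s:supp}.

\section{Background}\label{s:back}

Under the model $y_i=\bs x_i^T\bs\beta+e_i$ with independent $N(0,1)$ errors, the least-squares estimator has covariance matrix $\bs M^{-1}$. If $\bs\beta$ has a $N(\bs 0,\lambda^{-1}\bs I)$ prior, the posterior covariance matrix is $(\bs M+\lambda\bs I)^{-1}$; see \citet{dumouchel1994} for the use of such priors in design. We write the Bayesian $A$-criterion as
\[
A_\lambda(\bs M)=p^{-1}\tr\{(\bs M+\lambda\bs I)^{-1}\},\qquad \lambda>0.
\]
Throughout, $\alpha=n/p\ge1$ is a fixed rational number. The symbols $|\cdot|$, $\|\cdot\|$ and $\|\cdot\|_F$ applied to a matrix denote its determinant, operator norm and Frobenius norm, and $\preceq$ is the positive semidefinite order.

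\subsection{Efficiency Guarantees}

Suppose $\mathcal X$ spans $\R^p$, and let $\bs M_D$ and $\bs M_A$ be the information matrices of $D$- and $A$-optimal $n$-run designs. The $D$-efficiency of a design is $(|\bs M|/|\bs M_D|)^{1/p}$ and its $A$-efficiency is $\tr(\bs M_A^{-1})/\tr(\bs M^{-1})$. Singular designs have efficiency zero. Define
\[
\kappa_D(\alpha)=\frac1e\Big(\frac{\alpha}{\alpha-1}\Big)^{\alpha-1},\qquad
\kappa_A(\alpha)=1-\frac1\alpha,
\]
with $\kappa_D(1)=1/e$.

The searches most used in practice are row and coordinate exchange algorithms \citep{fedorov1972,meyer1995}. \citet{madan2019} proved that a design which no row exchange improves has $D$-efficiency at least $1-1/\alpha$. Better guarantees come from rounding an optimal approximate design, an approach that goes back to \citet{khachiyan1995}. The next result collects guarantees of \citet{nikolov2015}, \citet{singhxie2020} and \citet{nst2022}; see also \citet{lau2025}. It is not new, but we recall its short proof in Section~\ref{p:prop}.

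\begin{proposition}\label{prop}
For each fixed $\epsilon>0$, one can find in polynomial time a design with $D$-efficiency at least
\[
(1-\epsilon)\Big\{\frac{n!}{(n-p)!\,n^p}\Big\}^{1/p}\ge(1-\epsilon)\kappa_D(\alpha),
\]
and a design with $A$-efficiency at least $(1-\epsilon)(n-p+1)/n\ge(1-\epsilon)\kappa_A(\alpha)$.
\end{proposition}

\subsection{Hardness Results}\label{s:hard}

\citet{koutis2006} and \citet{civril2013} proved that the largest volume spanned by $j$ of a given set of vectors is NP-hard to approximate within $c^j$ for some $c>1$. \citet{disumma2015} obtained such a bound when $j$ equals the dimension. None of these results reaches the base $\sqrt e$ of Nikolov's algorithm. That base also appears in the Dvoretzky--Rogers lemma, whose limits were studied by \citet{pelczynski1991}. Examples on which a rounding method performs poorly do not, however, rule out other algorithms.

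Like \citet{civril2013}, we reduce from label cover. An instance consists of a bipartite graph with vertex classes $U$ and $V$, a label set $\Sigma$ for $U$, a label set $\{1,\dots,L\}$ for $V$, and a map $\pi_{uv}:\Sigma\to\{1,\dots,L\}$ for each edge $uv$. Labels $a_u$ and $b_v$ satisfy the edge if $\pi_{uv}(a_u)=b_v$. The value of the instance is the largest fraction of edges satisfied by one labeling. We write $v\sim u$ for adjacency.

We need instances in which most neighborhoods are representative samples of $V$. The following version is obtained from standard results by labeling walks on an expander, a device related to the fortification of \citet{moshkovitz2014}.

\begin{lemma}\label{l:lc}
For every $\delta>0$ there is an integer $L$ with the following property. For every power $t$ of $4$ there are a power $k\ge t$ of $4$, an integer $q$ and a finite set $\Sigma$ such that it is NP-hard to distinguish value $1$ from value at most $\delta$, among instances in which
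\begin{itemize}
\item the graph is simple, vertices of $U$ have degree $k$, and vertices of $V$ have degree $q$;
\item for every $f:V\to[0,1]$, the average $k^{-1}\sum_{v\sim u}f(v)$ has variance at most $1/t$ when $u$ is uniform on $U$.
\end{itemize}
\end{lemma}

\noindent It will matter that $t$ can be increased without changing $L$.

\section{Limits for the $D$- and $A$-criterion}\label{s:theory}

\subsection{Exchange Formulas}

A row exchange deletes one run and adds another. Let $\bs M_0$ be the information matrix after the deletion, and put $\bs R_0=(\bs M_0+\lambda\bs I)^{-1}$. Adding the run $\bs x$ gives
\begin{equation}\label{e:exchange}
\frac{|\bs M_0+\bs x\bs x^T+\lambda\bs I|}{|\bs M_0+\lambda\bs I|}=1+\bs x^T\bs R_0\bs x,\qquad
\bs x^T(\bs M_0+\bs x\bs x^T+\lambda\bs I)^{-1}\bs x=\phi(\bs x^T\bs R_0\bs x),
\end{equation}
where $\phi(z)=z/(1+z)$ is increasing and concave for $z\ge0$. The second quantity is the leverage of the new run. Leverages determine the Bayesian $A$-criterion, because $\bs R=(\bs M+\lambda\bs I)^{-1}$ satisfies
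\begin{equation}\label{e:lev}
1-\lambda A_\lambda(\bs M)=p^{-1}\sum_i\bs x_i^T\bs R\,\bs x_i .
\end{equation}
We will delete a group of runs at once, for which inequalities suffice.

\begin{lemma}\label{l:ex}
Let $\bs M=\bs M_0+\bs M_1$, where $\bs M_1$ is the information matrix of a group of runs and $\bs M_0$ is that of the remaining runs. Define $\bs R$ and $\bs R_0$ as above.
\begin{itemize}
\item[(a)] Every run $\bs x$ in the group has $\bs x^T\bs R\bs x\le\phi(\bs x^T\bs R_0\bs x)$.
\item[(b)] The leverages in the group sum to at most $\rank\bs M_1$. Moreover, $\bs R\preceq\bs R_0$ and $\tr(\bs R_0-\bs R)\le\lambda^{-1}\rank\bs M_1$.
\item[(c)] Any two $n\times p$ matrices $\bs X$ and $\bs Y$ satisfy
\[
\|(\bs X^T\bs X+\lambda\bs I)^{-1}-(\bs Y^T\bs Y+\lambda\bs I)^{-1}\|\le\lambda^{-3/2}\|\bs X-\bs Y\|.
\]
\end{itemize}
\end{lemma}

\subsection{The Bayesian $A$-criterion}

For a run drawn uniformly from the unit sphere, the quadratic form in \eqref{e:exchange} has mean $p^{-1}\tr\bs R_0$, which is close to $A_\lambda(\bs M)$. Substituting this value into \eqref{e:lev} suggests the equation
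\begin{equation}\label{e:g}
\lambda g+\alpha\,\phi(g)=1 .
\end{equation}
Let $g(\lambda)$ be its unique positive root. It is the limiting value of $A_\lambda$ for random designs, and this way of deriving it is standard in random matrix theory \citep{marchenko1967,bai2010}. Our main result says that an efficient search cannot always improve on this value, even when a nearly orthogonal design is available.

\begin{theorem}\label{t:main}
Fix a rational $\alpha\ge1$ and $\epsilon\in(0,1)$. Given a finite set $\mathcal X$ of rational unit vectors in $\R^p$, with $n=\alpha p$ an integer, it is NP-hard to distinguish the following cases:
\begin{itemize}
\item[(i)] some $n$-run design has $\bs M\succeq(1-\epsilon)\alpha\bs I$, and has $\bs M=\bs I$ if $\alpha=1$;
\item[(ii)] every $n$-run design has $A_\lambda(\bs M)\ge g(\lambda)-\epsilon$ for all $\lambda\ge\epsilon$.
\end{itemize}
\end{theorem}

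\noindent Every design here has $\tr\bs M=\alpha p$, so $\bs M=\alpha\bs I$ would be the best conceivable information matrix under either criterion.

\subsection{The Classical Criteria}

The $A$-criterion is recovered from $A_\lambda$ as $\lambda\to0$. The $D$-criterion is recovered by integration, since $A_\lambda(\bs M)$ is the derivative of $p^{-1}\log|\bs M+\lambda\bs I|$.

\begin{corollary}\label{c:D}
Fix a rational $\alpha\ge1$ and $\kappa>\kappa_D(\alpha)$. Unless $\mathrm P=\mathrm{NP}$, no polynomial-time algorithm guarantees $D$-efficiency $\kappa$ on all candidate sets with $n=\alpha p$.
\end{corollary}

\begin{corollary}\label{c:A}
Fix a rational $\alpha\ge1$ and $\kappa>\kappa_A(\alpha)$. Unless $\mathrm P=\mathrm{NP}$, no polynomial-time algorithm guarantees $A$-efficiency $\kappa$ on all candidate sets with $n=\alpha p$.
\end{corollary}

\noindent By Proposition~\ref{prop}, neither threshold can be lowered. The proofs show that even estimating the optimal criterion value within the factor $\kappa$ is NP-hard. The hardness statements also hold when each entry of a candidate list may be used only once, since every candidate can be listed $n$ times.

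\section{Examples}\label{s:ex}

\subsection{Saturated Designs}

When $n=p$, the $D$-criterion is determined by the largest absolute determinant that can be formed from $p$ candidates. \citet{nikolov2015} approximates this quantity, and the volume of the largest simplex in a polytope given by its vertices, within a factor $e^{p/2+o(p)}$. The base of this exponential is optimal.

\begin{corollary}\label{c:simplex}
For every $c\in(1,\sqrt e)$, it is NP-hard to approximate either of the following within a factor $c^p$: the largest absolute $p\times p$ minor of a rational matrix with $p$ columns, or the volume of the largest simplex in the convex hull of finitely many rational points in $\R^p$.
\end{corollary}

The two criteria behave very differently at this run size. A constant $D$-efficiency can be guaranteed. Corollary~\ref{c:A} shows that no positive constant $A$-efficiency can be guaranteed, although Proposition~\ref{prop} gives nearly $1/p$.

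\subsection{Larger Run Sizes}

Table~\ref{tab} lists the thresholds for several run sizes. As $\alpha$ grows, $1-\kappa_D(\alpha)\sim1/(2\alpha)$, whereas $1-\kappa_A(\alpha)=1/\alpha$. A polynomial-time guarantee of 95\% efficiency thus needs about ten runs per parameter under the $D$-criterion and twenty under the $A$-criterion.

\begin{table}[ht]
\centering
\caption{Thresholds for the efficiency that can be guaranteed in polynomial time.}\label{tab}
\medskip
\begin{tabular}{lcccccc}
\hline
Runs per parameter, $\alpha$ & 1 & 1.5 & 2 & 3 & 5 & 10\\
\hline
$\kappa_D(\alpha)$ & 0.368 & 0.637 & 0.736 & 0.828 & 0.898 & 0.950\\
$\kappa_A(\alpha)$ & 0 & 0.333 & 0.500 & 0.667 & 0.800 & 0.900\\
\hline
\end{tabular}
\end{table}

\section{A Candidate Set for Label Cover}\label{s:construct}

Hardness proofs for set cover attach a partition of a set to each label, so that an economical cover must use parts of a single partition \citep{lund1994,feige1998}. We attach an orthonormal basis to each label. Each candidate combines vectors from several bases, and enough sign patterns are offered that a consistent labeling fills the whole space with no dimension left over.

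Fix $\alpha$ and $\epsilon$ as in Theorem~\ref{t:main}. Because $\log_2 12$ is irrational, there are integers $\nu\ge0$ and $\mu$ such that $\rho=12^\nu2^\mu$ satisfies
\[
\max\{1,(1-\epsilon)\alpha\}\le\rho\le\alpha ;
\]
for $\alpha=1$ take $\nu=\mu=0$. Put
\[
\eta=\epsilon^{5/2}/12,\qquad \delta=\eta^6/\alpha,
\]
and let $L$ be given by Lemma~\ref{l:lc}. Choose a power $t$ of $4$ with $t\ge\max\{L/\eta^3,2^{-\mu}\}$, and let $k$, $q$ and $\Sigma$ be as in that lemma. Finally, let $m\ge kL/\eta$ be an integer with $\alpha m$ integral, to be fixed in Lemma~\ref{l:fix}. All these constants depend only on $\alpha$ and $\epsilon$.

Given an instance from Lemma~\ref{l:lc}, assign a block of $s=qm$ coordinates to each $v\in V$. A \emph{group} is a pair $\gamma=(u,j)$ with $u\in U$ and $1\le j\le m$, and we write $v\sim\gamma$ when $v\sim u$. Each $v$ is adjacent to exactly $s$ groups, and the total number of coordinates is
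\[
p=|V|s=|U|mk .
\]
For each $v\in V$ and $b\in\{1,\dots,L\}$, let $\bs O_{vb}$ be an $s\times s$ orthogonal matrix. After ordering the neighbors of $v$, index its columns by the groups adjacent to $v$. Let $\bs y_{\gamma vb}\in\R^p$ be column $\gamma$ of $\bs O_{vb}$, placed in block $v$ and padded with zeros. The candidates are the unit vectors
\begin{equation}\label{e:cand}
\bs x(\gamma,a,\bs h)=k^{-1/2}\sum_{v\sim u}h_v\,\bs y_{\gamma v\,\pi_{uv}(a)},
\qquad \gamma=(u,j),\quad a\in\Sigma,\quad \bs h\in\{\pm1\}^k .
\end{equation}
All candidates of one group lie in a subspace of dimension at most $kL$.

An \emph{allocation} is a list of at most $n=\alpha p$ triples $(\gamma,a,\bs h)$. Together with the matrices $\bs O_{vb}$ it determines a design. Let $n_\gamma$ be the number of its runs in group $\gamma$. We first consider a fixed allocation and random matrices.

\begin{lemma}\label{l:mean}
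Suppose the instance has value at most $\delta$, and let the $\bs O_{vb}$ be independent and Haar distributed on the orthogonal group. For every allocation and every $\lambda\ge\epsilon$,
\[
\E A_\lambda(\bs M)\ge g(\lambda)-9\eta\epsilon^{-3/2}.
\]
\end{lemma}

A search algorithm sees the matrices before it chooses the allocation, so we need one choice of matrices that works for all allocations. Put $K=\alpha L/\eta$, and call an allocation \emph{capped} if $n_\gamma\le Kk$ for every $\gamma$.

\begin{lemma}\label{l:fix}
There is an admissible $m$, depending only on $\alpha$ and $\epsilon$, and a deterministic polynomial-time rule that assigns rational orthogonal matrices $\bs O_{vb}$ to each instance, such that every capped allocation satisfies
\[
A_\lambda(\bs M)\ge\E A_\lambda(\bs M)-2\eta/\epsilon\qquad\text{for all }\lambda\ge\epsilon .
\]
The left side uses the assigned matrices. The expectation uses the same allocation and independent Haar matrices.
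\end{lemma}

\section{Discussion}\label{s:disc}

This paper identifies the best worst-case efficiency available in polynomial time under the $D$- and $A$-criteria. Two conclusions follow, assuming $\mathrm P\ne\mathrm{NP}$:
\begin{itemize}
\item Rounding an optimal approximate design gives the best possible constant guarantee at every fixed ratio of runs to parameters. No polynomial amount of additional exchanging can raise that constant.
\item The guarantee cannot be raised even if the candidate set is promised to contain a nearly orthogonal design.
\end{itemize}
These are worst-case statements. The candidate sets are artificial and the constants in their construction are very large. Our results do not say that good designs are hard to find for a particular region, such as the cube used in screening experiments.

Several questions remain. First, for saturated designs we do not know the rate at which the best guaranteed $A$-efficiency tends to zero. Second, when replication is forbidden and $\alpha>1$, our hardness results apply but Proposition~\ref{prop} does not, so we have not determined the thresholds in that setting. Finally, the random designs behind \eqref{e:g} suggest the threshold $(1-\alpha^{-1/2})^2$ for the $E$-criterion. A proof along our lines would require Lemma~\ref{l:mean} for negative $\lambda$, which we have not established.

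\section{Supplementary Materials}\label{s:supp}

\subsection{Proposition 1 Proof}\label{p:prop}

For either criterion, convex programming gives in polynomial time a probability distribution on $\mathcal X$ whose matrix $\bs N=\E\,\bs x\bs x^T$ has efficiency at least $1-\epsilon$ among all such distributions. These include the empirical distribution of an optimal $n$-run design.

Add $r$ independent draws from this distribution to a design with information matrix $\bs M_0$. By \eqref{e:exchange}, the determinant is affine in each $\bs x_i\bs x_i^T$, and so
\[
\E\Big|\bs M_0+\lambda\bs I+\sum_{i=1}^r\bs x_i\bs x_i^T\Big|
=\Big(1+\frac{\partial}{\partial z}\Big)^r|\bs M_0+\lambda\bs I+z\bs N|\;\Big|_{z=0}.
\]
This polynomial in $\lambda$ is computable in polynomial time. Taking $\bs M_0=\bs 0$ and $r=n$, its constant and linear coefficients give
\[
\E|\bs M|=\frac{n!}{(n-p)!}|\bs N|,\qquad
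\frac{\E\tr(\operatorname{adj}\bs M)}{\E|\bs M|}=\frac{\tr(\bs N^{-1})}{n-p+1}.
\]
Fix the runs one at a time. For the $D$-criterion, some choice at each step does not decrease the conditional expectation of $|\bs M|$. For the $A$-criterion, some choice keeps the denominator positive and does not increase the ratio of conditional expectations. This proves both guarantees. Lastly,
\[
\frac1p\sum_{i=0}^{p-1}\log\Big(1-\frac in\Big)\ge\int_0^1\log\Big(1-\frac z\alpha\Big)dz=\log\kappa_D(\alpha).\tag*{\qed}
\]

\subsection{Lemma 1 Proof}

We use three published results.
\begin{enumerate}
\item There is an $\epsilon_0>0$ for which it is NP-hard to distinguish satisfiable formulas from those in which at most a fraction $1-\epsilon_0$ of the clauses can be satisfied, when each clause has three distinct variables and each variable occurs in exactly five clauses \citep[Proposition 2.1.2]{feige1998}.
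\item If a label cover instance with fixed label sets has value at most $1-\epsilon_1$, its $\ell$-fold product has value at most $c^\ell$, where $c<1$ depends only on $\epsilon_1>0$ and the label sets \citep{raz1998}.
\item For an absolute constant $d_0$, a $d_0$-regular multigraph on any given number of vertices can be constructed in polynomial time so that all nontrivial eigenvalues of its transition matrix lie in $[-1/2,1/2]$ \citep[Chapters 21--22]{arora2009}.
\end{enumerate}

Join each clause of such a formula to its three variables. A clause is labeled by one of its seven satisfying assignments, and a variable by its truth value. The number of clauses is divisible by five. Split them into sets of five, and join each set to a new vertex by edges whose maps are constant. The two degrees are now $4$ and $5$. The value is $1$ for a satisfiable formula and at most $1-\epsilon_0/4$ in the other case. A suitable $\ell$-fold product has degrees $4^\ell$ and $5^\ell$, has $L=2^\ell$, and has value $1$ or at most $\delta$. Denote its vertex classes by $U_0$ and $V_0$.

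Place the multigraph from the third result on $U_0$. Let $U$ be the set of walks $u=(u_1,\dots,u_t)$, distinguishing walks that use different parallel edges, and let $V=V_0\times\{1,\dots,t\}$. Join $u$ to $(v,i)$ when $u_i\sim v$. A label of $u$ is a list of labels for $u_1,\dots,u_t$, and the map on this edge applies $\pi_{u_iv}$ to the $i$-th entry. The graph is simple, with $k=t4^\ell$ and $q=5^\ell d_0^{t-1}$.

Value $1$ is clearly preserved. Conversely, take a labeling of the new instance and fix $i$. Label each vertex of $U_0$ by the $i$-th entry of the label of a uniformly random walk that visits it at position $i$, and label $V_0$ as in copy $i$. The expected fraction of satisfied edges equals the satisfied fraction among the new edges at position $i$. Hence the value does not increase.

For $f:V\to[0,1]$, the average over the neighbors of $u$ has the form $t^{-1}\sum_if_i(u_i)$ with $f_i:U_0\to[0,1]$. A uniform walk is stationary, so the eigenvalue bound gives $\operatorname{Cov}\{f_i(u_i),f_j(u_j)\}\le2^{-|i-j|}/4$. The variance of the average is therefore at most $3/(4t)$. \qed

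\subsection{Lemma 2 Proof}

Part (a) follows from \eqref{e:exchange} and $\bs M\succeq\bs M_0+\bs x\bs x^T$.

For (b), the sum of the leverages is the trace of $\bs R^{1/2}\bs M_1\bs R^{1/2}$, whose eigenvalues lie in $[0,1]$. The matrix $\bs R_0-\bs R=\bs R_0\bs M_1\bs R$ has rank at most $\rank\bs M_1$ and lies between $\bs 0$ and $\lambda^{-1}\bs I$.

For (c), call the two inverses $\bs R_X$ and $\bs R_Y$. Then
\[
\bs R_X-\bs R_Y=\bs R_X(\bs Y-\bs X)^T\bs Y\bs R_Y+\bs R_X\bs X^T(\bs Y-\bs X)\bs R_Y .
\]
Both inverses have norm at most $1/\lambda$. Both $\bs Y\bs R_Y$ and $\bs R_X\bs X^T$ have norm at most $\sup_{\sigma\ge0}\sigma/(\sigma^2+\lambda)=1/(2\sqrt\lambda)$. \qed

\subsection{Lemma 3 Proof}

Fix the allocation and $\lambda\ge\epsilon$. Let $\bs R=(\bs M+\lambda\bs I)^{-1}$, and let $\bs R_\gamma$ be the corresponding inverse after the runs of group $\gamma$ are deleted. Write $\tr_v$ for the trace of the diagonal block belonging to $v$, and put
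\[
g_v=s^{-1}\E\tr_v\bs R\in[0,1/\lambda],\qquad \bar g=|V|^{-1}\sum_vg_v=\E A_\lambda(\bs M).
\]
For $\gamma=(u,j)$ and $v\sim u$, let $w_{\gamma vb}$ be $1/k$ times the number of runs in group $\gamma$ whose label $a$ has $\pi_{uv}(a)=b$. Call column $\gamma$ of $\bs O_{vb}$ \emph{heavy} if $w_{\gamma vb}>\eta^2$, and \emph{light} otherwise. Call $v$ \emph{bad} if some $\bs O_{vb}$ has more than $\eta s$ heavy columns. None of these definitions depends on the realized matrices.

\medskip\noindent\emph{Step 1: at most a fraction $2\eta$ of the vertices of $V$ are bad.}
Let $\beta$ be this fraction. Give each bad $v$ a label $b_v$ that witnesses its badness, and label the other vertices of $V$ arbitrarily. For each $u$, choose $j$ uniformly, choose a run uniformly from group $(u,j)$, and give $u$ the label of that run. If the group is empty, use any label.

There are $p/m$ edges, so the expected fraction of satisfied edges is at least
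\[
p^{-1}\sum_{(\gamma,v)}k\,w_{\gamma vb_v}/n_\gamma ,
\]
where the sum is over pairs with $v$ bad and column $\gamma$ of $\bs O_{vb_v}$ heavy. There are at least $\beta\eta p$ such pairs. At most $\eta^2p/k$ groups have $n_\gamma>\alpha k/\eta^2$, and they account for at most $\eta^2p$ pairs. Each remaining pair contributes at least $\eta^4/\alpha$ to the sum. Therefore
\[
(\beta\eta-\eta^2)\,\eta^4/\alpha\le\delta=\eta^6/\alpha,
\]
which gives $\beta\le2\eta$.

\medskip\noindent\emph{Step 2: the quadratic form in one block.}
Suppose $v$ is not bad. Fix $\gamma\sim v$ and a label $b$, and write $\bs y=\bs y_{\gamma vb}$. We claim that
\begin{equation}\label{e:block}
\E\,\bs y^T\bs R_\gamma\bs y\le g_v+3\eta/\lambda+2\eta\lambda^{-3/2}.
\end{equation}
Start with the design from which group $\gamma$ has been deleted. In the expressions \eqref{e:cand} for its runs, erase every term that uses a light column of this one matrix $\bs O_{vb}$. Let $\bs R'$ be the resulting posterior covariance matrix.

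The design matrix changes by $\sum_{\gamma'}\bs c_{\gamma'}\bs y_{\gamma'vb}^T$, summed over the light columns $\gamma'\ne\gamma$. The vectors $\bs c_{\gamma'}$ have disjoint supports, since each run belongs to one group, and $\|\bs c_{\gamma'}\|^2=w_{\gamma'vb}\le\eta^2$. The vectors $\bs y_{\gamma'vb}$ are orthonormal. The change therefore has operator norm at most $\eta$, and Lemma~\ref{l:ex}(c) gives
\begin{equation}\label{e:erase}
\|\bs R'-\bs R_\gamma\|\le\eta\lambda^{-3/2}.
\end{equation}

The matrix $\bs R'$ depends on $\bs O_{vb}$ only through its heavy columns other than $\gamma$. Condition on those columns and on all the other matrices. Then $\bs y$ is uniform on the unit sphere of a subspace of block $v$ of dimension at least $(1-\eta)s$. Since $\bs 0\preceq\bs R'\preceq\lambda^{-1}\bs I$ and $\eta<1/2$,
\[
\E\,\bs y^T\bs R'\bs y\le\frac{\E\tr_v\bs R'}{(1-\eta)s}\le s^{-1}\E\tr_v\bs R'+2\eta/\lambda .
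\]
Lemma~\ref{l:ex}(b) gives $\tr_v\bs R_\gamma\le\tr_v\bs R+kL/\lambda$, and $kL/s\le\eta$ by the choice of $m$. Applying \eqref{e:erase} once to the quadratic form and once to the trace proves \eqref{e:block}.

\medskip\noindent\emph{Step 3: exchanges of sign.}
Let $\bs x=k^{-1/2}\sum_{v\sim u}h_v\bs y_v$ be a run of group $\gamma=(u,j)$, where $\bs y_v=\bs y_{\gamma v\,\pi_{uv}(a)}$. Exchange $\bs y_v$ for $-\bs y_v$ by negating the corresponding column of its matrix. This preserves the Haar distribution and leaves the other vectors $\bs y_{v'}$ unchanged. It also leaves $\bs R_\gamma$ unchanged, because only group $\gamma$ uses that column. The cross terms of the quadratic form thus have mean zero, and
\begin{equation}\label{e:sign}
\E\,\bs x^T\bs R_\gamma\bs x=k^{-1}\sum_{v\sim u}\E\,\bs y_v^T\bs R_\gamma\bs y_v .
\end{equation}

Put $f(v)=1$ if $v$ is bad and $f(v)=\lambda g_v$ otherwise. By Step 1, the mean $\bar f$ of $f$ is at most $\lambda\bar g+2\eta$. With $g_v$ replaced by $f(v)/\lambda$, inequality \eqref{e:block} holds for every $v$, since its left side never exceeds $1/\lambda$.

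Call $u$ and its groups \emph{exceptional} if $k^{-1}\sum_{v\sim u}f(v)>\bar f+\eta$. This neighborhood average has mean $\bar f$ by regularity. Lemma~\ref{l:lc} and Chebyshev's inequality show that the fraction of exceptional groups is at most $1/(t\eta^2)\le\eta/L$. For a run in any other group, \eqref{e:sign} gives
\begin{equation}\label{e:run}
\E\,\bs x^T\bs R_\gamma\bs x\le\bar g+6\eta/\lambda+2\eta\lambda^{-3/2}\le\bar g+\zeta,
\qquad \zeta=8\eta\epsilon^{-3/2}.
\end{equation}

\medskip\noindent\emph{Step 4: summing the leverages.}
There are $p/k$ groups in all, and by Lemma~\ref{l:ex}(b) each has total leverage at most $kL$. The exceptional groups therefore have total leverage at most $\eta p$, however many runs they contain. Every other run has expected leverage at most $\phi(\bar g+\zeta)$, by Lemma~\ref{l:ex}(a), Jensen's inequality and \eqref{e:run}. Taking expectations in \eqref{e:lev} yields
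\[
1-\lambda\bar g\le\alpha\,\phi(\bar g+\zeta)+\eta .
\]
Hence $z=\bar g+\zeta+\eta/\lambda$ satisfies $\lambda z+\alpha\phi(z)\ge1$. The left side increases with $z$, so $z\ge g(\lambda)$. Since $\zeta+\eta/\lambda\le9\eta\epsilon^{-3/2}$, the lemma follows. \qed

\subsection{Lemma 4 Proof}

We use the following concentration inequality \citep[Theorem 5.17]{meckes2019}. Take finitely many independent $s\times s$ orthogonal matrices, each Haar distributed conditionally on a prescribed determinant. If a function $S$ of these matrices is $\Lambda$-Lipschitz for the distance $(\sum_i\|\bs P_i-\bs P_i'\|_F^2)^{1/2}$, then
\begin{equation}\label{e:conc}
\Pr(S\le\E S-z)\le\exp\{-(s-2)z^2/(24\Lambda^2)\},\qquad z>0.
\end{equation}

\medskip\noindent\emph{Step 1: reduction to finitely many moments.}
Put $B=KkL$. For a capped allocation, any orthogonal matrices and any $\bs z\in\R^p$, the Cauchy--Schwarz inequality applied to \eqref{e:cand} gives
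\[
\bs z^T\bs M\bs z\le Kk\sum_{v,b}\sum_{\gamma\sim v}(\bs y_{\gamma vb}^T\bs z)^2=B\|\bs z\|^2 .
\]
Thus $\bs Q=\bs I-\bs M/B$ satisfies $\bs 0\preceq\bs Q\preceq\bs I$, and
\[
(\bs M+\lambda\bs I)^{-1}=\sum_{i\ge0}c_i\bs Q^i,\qquad c_i=\frac{B^i}{(B+\lambda)^{i+1}},\qquad\sum_{i\ge0}c_i=\frac1\lambda .
\]
Choose $r$ with $\{B/(B+\epsilon)\}^r\le\eta$. Then $\sum_{i>r}c_i\le\eta/\epsilon$ for all $\lambda\ge\epsilon$. It is therefore enough to assign the matrices so that, for every capped allocation,
\begin{equation}\label{e:moments}
s^{-1}\tr_v\bs Q^i>s^{-1}\E\tr_v\bs Q^i-\eta\qquad(v\in V,\ 1\le i\le r).
\end{equation}
The constants $B$ and $r$ do not depend on $m$ or on the instance.

\medskip\noindent\emph{Step 2: the moments are local.}
Link two vertices of $V$ if they have a common neighbor in $U$. This graph has maximum degree at most $qk$. Color it greedily with $C=(qk+1)^{2r}$ colors so that distinct vertices within distance $2r$ have different colors. We will set $\bs O_{vb}=\bs P_{c(v)b}$, where $c(v)$ is the color of $v$ and $(\bs P_{cb})$ is one fixed family of $CL$ orthogonal matrices.

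The block of $\bs M$ indexed by two distinct unlinked vertices is zero. For $i\le r$, the quantity $S=s^{-1}\tr_v\bs Q^i$ consequently depends only on the submatrix $\bs X_v$ of the design formed by the blocks within distance $r$ of $v$. These blocks have distinct colors. If the $\bs P_{cb}$ are independent Haar matrices, then $\E S$ is exactly the expectation on the right of \eqref{e:moments}.

Regard $S$ as a function of $(\bs P_{cb})$. Each nonzero row of $\bs X_v$ is specified by its index $j\in\{1,\dots,m\}$ and by the following information for each color: either the row does not meet that block, or it does so with a given neighbor position, label and sign. There are at most $m(1+2qL)^C$ such row types. Rows of the same type belong to the same group, so each type occurs at most $Kk$ times. The multiplicities of the types, the color of $v$ and the exponent $i$ determine the function $S$. Over all instances, vertices and capped allocations, the number of functions that arise is therefore at most
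\begin{equation}\label{e:count}
Cr(Kk+1)^{m(1+2qL)^C}=e^{O(m)} .
\end{equation}

\medskip\noindent\emph{Step 3: concentration.}
The block of $\bs X_v$ with color $c$ equals $\sum_b\bs W_{cb}\bs P_{cb}^T$, where $\bs W_{cb}$ depends only on the allocation. It has entries in $\{0,\pm k^{-1/2}\}$, at most one nonzero entry per row, and at most $Kk$ nonzero entries per column. Hence $\|\bs W_{cb}\|^2\le K$. For a fixed color, different labels $b$ occupy disjoint sets of rows.

For two families at distance $d$, it follows that $\|\bs X_v-\bs X_v'\|_F\le\sqrt K\,d$. Both matrices have operator norm at most $\sqrt B$. Thus $\bs Q_v=\bs I-\bs X_v^T\bs X_v/B$ changes by at most $2\sqrt{K/B}\,d\le2d$ in Frobenius norm. As $\|\bs Q_v\|\le1$, its $i$-th power changes by at most $2rd$. The Cauchy--Schwarz inequality on a block of order $s$ now shows that $S$ is Lipschitz with constant $\Lambda=2r/\sqrt s$.

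Negating the first column of $\bs P_{cb}$ changes the sign of its determinant and moves it a distance $2$. The conditional means of $S$, given all the determinants, therefore differ from $\E S$ by at most $2\Lambda\sqrt{CL}$. This is at most $\eta/2$ when $m$ is large. Applying \eqref{e:conc} conditionally gives
\[
\Pr(S\le\E S-\eta)\le\exp\{-s(s-2)\eta^2/(384r^2)\}.
\]
Since $s=qm$, this probability is $e^{-\Omega(m^2)}$. By \eqref{e:count}, for a sufficiently large admissible $m$ some family satisfies $S>\E S-\eta$ for all the functions at once.

These finitely many strict inequalities define an open set. Rational orthogonal matrices are dense in the orthogonal group, by the Cayley transform and a change of sign of one column. We may therefore take the family to be rational. It depends only on $\alpha$ and $\epsilon$, so it is a constant part of the reduction. The only work that depends on the instance is the greedy coloring. \qed

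\subsection{Theorem 1 Proof}

Given an instance from Lemma~\ref{l:lc}, output the candidates \eqref{e:cand}, using the matrices from Lemma~\ref{l:fix}. They are rational because $k$ is a power of $4$. There are at most $|U|m|\Sigma|^t2^k=O(p)$ of them, and they are computed in polynomial time.

Suppose the labeling $(a_u,b_v)$ satisfies every edge. The $p$ vectors $\bs y_{\gamma vb_v}$ with $v\sim\gamma$ then form an orthonormal basis of $\R^p$. The number $\rho k$ is a product of $12$'s and $2$'s, so Kronecker products give a Hadamard matrix of that order. Keep $k$ of its columns. The resulting $\rho k$ rows $\bs h^T$ satisfy $\sum\bs h\bs h^T=\rho k\bs I$. For each group $\gamma=(u,j)$, take the runs $\bs x(\gamma,a_u,\bs h)$ corresponding to these rows. This uses $\rho p\le n$ runs and gives
\[
\bs M=\rho\sum_\gamma\sum_{v\sim\gamma}\bs y_{\gamma vb_v}\bs y_{\gamma vb_v}^T=\rho\bs I .
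\]
Adding $n-\rho p$ arbitrary runs gives a design as in case (i).

Suppose instead that the value is at most $\delta$. Take any $n$-run design, represent it by an allocation, and let $\lambda\ge\epsilon$. Delete all groups with $n_\gamma>Kk$, and let $\bs M_0$ be the information matrix of the remaining capped allocation. At most $n/(Kk)$ groups are deleted, so $\rank(\bs M-\bs M_0)\le nL/K=\eta p$. Lemmas~\ref{l:ex}(b), \ref{l:fix} and \ref{l:mean}, in that order, give
\[
A_\lambda(\bs M)\ge A_\lambda(\bs M_0)-\frac\eta\epsilon
\ge\E A_\lambda(\bs M_0)-\frac{3\eta}\epsilon
\ge g(\lambda)-12\eta\epsilon^{-3/2}=g(\lambda)-\epsilon .
\]
This is case (ii). \qed

\subsection{Corollary 1 Proof}

With $g=g(\lambda)$, define
\[
\Psi(\lambda)=\alpha\log(1+g)-\log g+\lambda g-1 .
\]
By \eqref{e:g}, the partial derivative of this expression with respect to $g$ vanishes, so $\Psi'(\lambda)=g(\lambda)$. As $\lambda\to\infty$ we have $g\to0$ and $\lambda g\to1$, whence $\Psi(\lambda)-\log\lambda\to0$. As $\lambda\to0$ we have $\lambda g\to0$, while $g\to1/(\alpha-1)$ if $\alpha>1$ and $g\to\infty$ if $\alpha=1$. In both cases $\Psi(\lambda)\to\log\{\alpha\kappa_D(\alpha)\}$.

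Consider case (ii) of Theorem~\ref{t:main}, and let $T>1$. Since $\tr\bs M=\alpha p$, the arithmetic--geometric mean inequality gives $|\bs M+T\bs I|^{1/p}\le\alpha+T$. Every design therefore satisfies
\begin{align*}
p^{-1}\log|\bs M|&\le p^{-1}\log|\bs M+T\bs I|-\int_\epsilon^TA_\lambda(\bs M)\,d\lambda\\
&\le\{\log(\alpha+T)-\Psi(T)\}+\Psi(\epsilon)+\epsilon T .
\end{align*}
Choosing $T$ large and then $\epsilon$ small brings the right side arbitrarily close to $\log\{\alpha\kappa_D(\alpha)\}$. In case (i), the optimal value of $|\bs M|^{1/p}$ is at least $(1-\epsilon)\alpha$. For small enough $\epsilon$, the criterion value of a design with efficiency $\kappa>\kappa_D(\alpha)$ thus distinguishes the two cases. Candidate sets that do not span $\R^p$ cannot be in case (i) and can be recognized beforehand. \qed

\subsection{Corollary 2 Proof}

In case (i) of Theorem~\ref{t:main}, some design has $p^{-1}\tr(\bs M^{-1})\le1/\{(1-\epsilon)\alpha\}$. In case (ii), every nonsingular design has
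\[
p^{-1}\tr(\bs M^{-1})\ge A_\epsilon(\bs M)\ge g(\epsilon)-\epsilon .
\]
As $\epsilon\to0$, the first bound divided by the second tends to $(\alpha-1)/\alpha$, including the limit $0$ when $\alpha=1$. For small enough $\epsilon$, a design with efficiency $\kappa>\kappa_A(\alpha)$ therefore distinguishes the two cases. \qed

\subsection{Corollary 3 Proof}

Take $\alpha=1$ and choose $c<c_1<\sqrt e$. A saturated design has $|\bs M|=|\bs X|^2$. By the proof of Corollary~\ref{c:D}, it is NP-hard to decide whether the largest absolute determinant $\Delta$ formed from $p$ candidates equals $1$ or is at most $c_1^{-p}$. This proves the first assertion.

The volume of a simplex is a convex function of each vertex. A largest simplex in the convex hull of $\mathcal X\cup\{\bs 0\}$ can therefore be chosen with its vertices in that set. Expanding its determinant along the column of ones shows that its volume lies between $\Delta/p!$ and $(p+1)\Delta/p!$. For large $p$ we have $(p+1)c^p<c_1^p$, so an approximation within $c^p$ distinguishes the two cases. Instances of bounded dimension can be solved by enumeration in polynomial time. \qed

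\end{document}
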